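\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem*{keylemma}{Key Lemma}
\newcommand{\I}{\mathbb I}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Hyperbolicity of the full renormalization horseshoe]{Hyperbolicity of the full renormalization horseshoe for multimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the full renormalization horseshoe for multimodal maps of type $N$ is uniformly hyperbolic, with $N$-dimensional unstable spaces. There is no restriction on the combinatorics. The proof also covers unimodal maps of every even degree. The transverse expansion is deduced from the complex bounds by an estimate for Poincar\'e series of quadratic differentials.
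\end{abstract}
\maketitle

\section{Introduction}

Feigenbaum \cite{F} and Coullet--Tresser \cite{CT} proposed to explain universality in one-dimensional dynamics by the hyperbolicity of a renormalization operator. For unimodal maps with bounded combinatorics, contraction along hybrid classes is due to Sullivan \cite{Su} and McMullen \cite{M3}, and transverse expansion to Lyubich \cite{L1}. Lyubich \cite{L2} then proved hyperbolicity of the full horseshoe, in which all real combinatorics occur. His proof uses the growth of moduli in the principal nest, which is special to a single quadratic critical point. Avila and Lyubich \cite{AL} constructed the full horseshoe for unimodal maps of any even degree and proved contraction, leaving the transverse direction for later work.

Smania \cite{Sm1} developed the theory for \emph{multimodal maps of type $N$}, which are compositions of $N$ unimodal maps. In \cite{Sm2} he proved hyperbolicity for bounded combinatorics. He asked whether the bound can be removed, and named the transverse direction as the main difficulty. Wang \cite{W} constructed the full horseshoe for these maps, showed that it is conjugate to a full shift, and proved contraction along hybrid classes. Recently Lin, Shen and Wang \cite{LSW} showed that hybrid classes are locally submanifolds of the expected codimension. To our knowledge, transverse expansion for unbounded combinatorics was not known for any $N\ge2$.

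Let $\I=[-1,1]\times\Z/N$ and $\C_N=\C\times\Z/N$. As in \cite{Sm2}, we record a multimodal map by its unimodal factors. An \emph{extended map} is a map of $\I$ of the form
\[
F(x,j)=(f_j(x),j+1),\qquad f_j(x)=\phi_j(x^d),
\]
where $\phi_j$ is real-analytic on $[0,1]$, $\phi_j'<0$, $0\le\phi_j(0)\le1$ and $\phi_j(1)=-1$. We assume that \emph{either $d=2$ and $N$ is arbitrary, or $N=1$ and $d$ is any even integer}. This assumption is used only to quote the complex bounds (Theorem~\ref{bounds}).

Let $\RR$ be the renormalization operator, and let $\CC(\eps)$ be the set of extended maps with a polynomial-like extension of modulus at least $\eps$. The \emph{full horseshoe} $\mathcal A$ is the union of the orbits $(F_k)_{k\in\Z}$ of $\RR$ that stay in some $\CC(\eps)$. For $d=2$, composing the factors gives the horseshoe of \cite[Theorem A]{W}. The tangent space $\BB_F$ consists of the holomorphic perturbations of $F$ on its polynomial-like domain $U_F$, with the supremum norm. Precise definitions are in Section~2.

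\begin{TA}
There are $m\ge1$, $C>1$ and $\theta<1$ with the following property. Along every orbit $(F_k)_{k\in\Z}$ in $\mathcal A$ there are splittings $\BB_{F_k}=E^s_k\oplus E^u_k$, with $\dim E^u_k=N$ and with projections of norm at most $C$, such that for all $n\ge m$:
\begin{enumerate}
\item $D\RR^n(E^s_k)\subset E^s_{k+n}$, and $\|D\RR^nv\|\le C\theta^n\|v\|$ for $v\in E^s_k$;
\item $D\RR^n(E^u_k)=E^u_{k+n}$, and $\|D\RR^nv\|\ge C^{-1}\theta^{-n}\|v\|$ for $v\in E^u_k$.
\end{enumerate}
\end{TA}

Two things have to be shown. One is expansion modulo the space $E^s_F$ of horizontal vectors. The other is that the horizontal part of a vector cannot outgrow its transverse part. Since $\mathcal A$ is not compact and there is no uniform bound on $D\RR$, neither follows from the arguments for bounded combinatorics. We prove both for all infinitely renormalizable polynomial-like maps. Write $[v]$ for the class of $v$ modulo horizontal vectors.

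\begin{TB}
There is $\theta<1$, and for each $\eps>0$ there are $m$ and $C$, such that the following hold for every infinitely renormalizable $F\in\CC(\eps)$, every $v\in\BB_F$ and every $n\ge m$:
\begin{enumerate}
\item $\|D\RR^nv\|\le C\theta^n\|v\|$ if $v\in E^s_F$;
\item $\|[D\RR^nv]\|\ge C^{-1}\theta^{-n}\|[v]\|$;
\item $\|D\RR^nv\|\le C\big(\theta^n\|v\|+\|[D\RR^nv]\|\big)$.
\end{enumerate}
\end{TB}

Part (1) is an infinitesimal form of the contraction in \cite{AL,W}. Parts (2) and (3) rest on the next estimate. In it, $P$ is the postcritical set, $p_k$ is the period of the $k$-th renormalization, and $V_J$ is a polynomial-like range around a periodic interval $J$. A level is \emph{separated} if each of its intervals is at a definite relative distance from the rest of $P$. Of two consecutive deep levels, at least one is separated.

\begin{keylemma}
Let $F\in\CC(\eps)$ be infinitely renormalizable. Let $J$ be a critical interval of a separated level $k$, where $k=0$ or $k\ge m(\eps)$. Let $S$ be an integrable holomorphic quadratic differential on $U_F\setminus P$, and let $Q=\sum_{n\ge0}t^nF_*^nS$ with $0<t<1$ and $t^{p_k}\ge1/2$. Then
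\[
|Q(z)|\le C(\eps,\delta)\,|J|^{-2}\|S\|_1\qquad\text{for }z\in V_J\text{ with }\dist(z,J)\ge\delta|J|.
\]
\end{keylemma}

The bound comes from cancellation under push-forward. This is Thurston's contraction principle \cite{DH2}, which has been used for transversality in \cite{E,LSS}. The idea of making such cancellation uniform by compactness goes back to McMullen \cite{M1}. The reduction of hyperbolicity to a cohomological equation follows \cite{L1,ALM,Sm2}. The additional ingredient here is a Harnack inequality for $Q$ (Lemma~\ref{harnack}), which gives the compactness regardless of the combinatorics.

We also obtain a statement in parameter space. For $b\in[-2,-1]^N$, let $F_b$ be the extended map with $f_j(z)=b_jz^d-b_j-1$.

\begin{TC}
There are $m$, $C$ and $\theta<1$ such that, at every infinitely renormalizable parameter $b$, the derivative of $\RR^nF_b$ in any direction $u\in\R^N$ has distance at least $C^{-1}\theta^{-n}|u|$ from the horizontal space, for all $n\ge m$.
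\end{TC}

We do not prove that the infinitely renormalizable parameters have Lebesgue measure zero when $N\ge2$ (see \cite{Sm2} for bounded combinatorics). Our estimates concern the first derivative of $\RR^n$, and they do not control the distortion of its Jacobian over parameter windows.

Section~2 describes the periodic intervals and the horizontal vectors. The Key Lemma is proved in Section~3, and the transverse expansion in Section~4. Section~5 treats the contraction and completes the proofs of Theorems A, B and C.

\section{The renormalization operator and horizontal vectors}

A function, vector field or differential on $\C_N$ is \emph{symmetric} if it is invariant under rotation by the $d$-th roots of unity. For a vector field this means $\alpha(\omega z)=\omega\alpha(z)$. It is \emph{real} if it is invariant under complex conjugation. A \emph{linear field} equals $c_jz$ on the $j$-th fiber. We write
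\[
\Delta_F\alpha=\alpha\circ F-F'\alpha .
\]

\subsection{Extended maps and renormalization}

A \emph{cycle} of period $p$ is a family of $p$ closed intervals in $\I$ with disjoint interiors, which covers the critical points and is permuted cyclically, each interval being mapped into its successor. We write $J_r$ for the $r$-th successor of $J$. The map $F$ is \emph{renormalizable} if it has a cycle with $p>N$. Take the least such $p$, and enlarge the intervals so that $F(\partial J)\subset\partial J_1$; see \cite[\S2.1]{Sm2}.

The $N$ \emph{critical} intervals are then centered at $0$, and the others map homeomorphically onto their successors. For critical $J$, let $\ell=\ell(J)\ge1$ be minimal with $J_\ell$ critical, and let $-\lambda_J$ be the periodic endpoint of $J$. The $N$ maps $x\mapsto F^\ell(\lambda_Jx)/\lambda_{J_\ell}$, taken in the order of the cycle, form $\RR F$.

Let $F$ be infinitely renormalizable and put $F_k=\RR^kF$. In the same way, $F_k$ comes from a cycle of $F$, the cycle of \emph{level} $k$, whose period is $p_k$. Level $0$ consists of the fibers of $\I$. Let $P$ be the closure of the union of the critical orbits.

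An interval of level $k+1$ contains no endpoint of level $k$. Otherwise some such interval and its $p_k$-th successor would contain the same periodic endpoint and lie on the same side of it. Hence $P$ contains no endpoint of any level, and no periodic point.

\subsection{Complex bounds}

We write $F\in\CC(\eps)$ if $F$ extends to $F:U\to V$, where $\I\subset U\Subset V$, the fibers of $U$ and $V$ are Jordan discs invariant under conjugation, $F$ is proper of degree $d$ on each fiber, and each fiber of $V\setminus\overline U$ has modulus at least $\eps$. The class $\CC(\eps)$ is compact, and the filled Julia set $K=K(F)$ does not depend on the extension \cite[Theorems 5.8 and 5.11]{M2}.

The inverse branch of $F^N$ at $-1$ maps a fiber of $V\setminus[0,\infty)$ onto a proper subdomain of itself. By the Schwarz lemma and compactness, the cycle of $-1$ is uniformly repelling, and real points outside $\I$ escape at a uniform rate.

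\begin{Theorem}[Complex bounds]\label{bounds}
There is $\eps_0>0$ such that for every $\eps>0$ there is $n(\eps)$ with the following property. If $F\in\CC(\eps)$ is infinitely renormalizable and $n\ge n(\eps)$, then $\RR^nF\in\CC(\eps_0)$.
\end{Theorem}

For $d=2$ this is Shen's theorem \cite{Sh}, in the form given in \cite[\S4.3 and \S5]{W}. The statement there concerns the composition. Dividing its fundamental annulus into $N$ annuli and pulling back gives the form above. For $N=1$ see \cite{LvS,LY,AL}. In particular $\mathcal A\subset\CC(\eps_0)$.

Fix for each $F$ an extension $F:U_F\to V_F$ with analytic boundaries. We choose these so that, over each $\CC(\eps)$, they have bounded geometry and admit a larger polynomial-like extension with a definite collar. Let $\BB_F$ be the space of symmetric functions that are holomorphic on $U_F$, continuous on its closure, and zero at $-1$.

Let $u$ be symmetric and holomorphic near $\I$. There is a unique linear field $A$ such that $\Pi u:=u-\Delta_FA$ vanishes at $-1$, and $\Pi$ is uniformly bounded because $-1$ is uniformly repelling. Differentiating the definition of $\RR^k$ gives
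\begin{equation}\label{DR}
\begin{aligned}
D\RR^kv&=\Pi\big(x\mapsto\partial_vF^\ell(\lambda_Jx)/\lambda_{J_\ell}\big),\\
\partial_vF^\ell(z)&=\sum_{r=0}^{\ell-1}DF^{\ell-r-1}(F^{r+1}z)\,v(F^rz),
\end{aligned}
\end{equation}
where $J$ runs over the critical intervals of level $k$. The right side is unchanged if $v$ is replaced by $v+\Delta_FA$ with $A$ linear.

\subsection{Geometry of the cycles}

From now on $F\in\CC(\eps)$ is infinitely renormalizable, $\eps\le\eps_0$, and $U=U_F$, $V=V_F$. We consider only levels $k$ with $F_k\in\CC(\eps)$. These include $k=0$ and all $k\ge n(\eps)$. The constants $C$ and $c$ and the large integer $m$ depend only on $\eps$, $N$ and $d$. Let $D(J,\eta)$ be the complex $\eta|J|$-neighborhood of $J$.

For critical $J$, the inverse of $F^{\ell-1}:J_1\to J_\ell$ extends univalently to $\lambda_{J_\ell}V_{F_k}$. The critical values of $F$ are real. So the intermediate inverse branches are univalent, with values in $U$, on any conjugation-invariant disc around $J_\ell$ contained in both this domain and $V$. By Koebe's theorem, all of them have bounded distortion on a definite neighborhood of $J_\ell$.

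\begin{Lemma}\label{geom}
There is $\eta>0$ such that the following hold at every level $k\ge1$. Call a level \emph{separated} if $\dist(J,P\setminus J)\ge\eta|J|$ for all its intervals $J$.
\begin{enumerate}
\item Two distinct intervals $J,J'$ of level $k$ either touch or satisfy $\dist(J,J')\ge\eta|J|$. In both cases $J'\not\subset D(J,\eta)$.
\item An interval of level $k$ is shorter, by a factor of at least $1+\eta$, than the interval of level $k-1$ containing it.
\item If two intervals of level $k$ touch, then $p_k=2p_{k-1}$, and all intervals of level $k$ touch in pairs at their periodic endpoints.
\item If $p_k=2p_{k-1}$, then level $k-1$ is separated, and corresponding critical intervals of levels $k-1$ and $k$ have comparable lengths.
\end{enumerate}
Thus if level $k$ is not separated, its intervals touch and level $k-1$ is separated.
\end{Lemma}

\begin{proof}
Put $p=p_k$. On a definite neighborhood of $J$, the map $F^p$ is conjugate with bounded distortion to $F_k^N$ near a fiber of $\I$. So for small $\eta$, a real point $x$ with $0<\dist(x,J)<\eta|J|$ is escaping during its first four iterates under $F^p$. In particular $F^{2p}(x)\ne F^{4p}(x)$.

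No endpoint of level $k$ or $k-1$ has this property, which proves (1) and (2). If $p_{k+1}=2p$, no endpoint of level $k+1$ has it either. Then the intervals of level $k+1$ outside $J$ miss $D(J,\eta)$, which gives the separation in (4). For the lengths in (4), use the coordinates of $F_{k-1}$. The periodic endpoint $b$ of a critical interval of level $k$ satisfies $1\le|DF_{k-1}^{2N}(b)|\le C|b|$.

For (3), suppose that $J$ and $J_r$, with $0<r<p$, share an endpoint $b$. They lie in one interval of level $k-1$, so we may replace $F$ by $F_{k-1}$ and assume $k=1$. We have $F^p(b)\in\partial J\cap\partial J_r$, so $b$ is the periodic endpoint of both. Hence $F^r$ fixes $b$ and exchanges its two sides, and $2r=p$. The unions $J_i\cup J_{i+r}$ form a cycle of period $r$, so $r=N$ by the minimality of $p$.
\end{proof}

By (2), the intervals shrink uniformly. So for $k\ge m$ the whole cycle of domains of $F_k$ lies in $U$, and \eqref{DR} defines a bounded operator $\BB_F\to\BB_{F_k}$.

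Let $k$ be a separated level, with $k=0$ or $k\ge m$. Pull $U_{F_k}$ back by a bounded number of iterates of $F_k$. This gives, around each critical $J$, two polynomial-like ranges $V_J\Subset W_J\subset U$ with $W_J\cap P\subset J$. Pulling these back along the cycle defines $V_J\Subset W_J$ for the other intervals. Then for all $J$ of level $k$,
\[
W_J\cap P\subset J,\qquad\diam V_J\le C|J|,\qquad\dist(V_J,\partial W_J)\ge c|J|.
\]
Every interval meets $P$. So if $V_J$ meets $V_{J'}$, then $|J|\asymp|J'|$. Since the intervals have disjoint interiors, \emph{the sets $V_J$ of one level overlap with bounded multiplicity}.

For a critical interval $J$ of any level $k$, let $D_J$ be the union of the $d$ rotated copies of $D(J,\eta_1)$. We have $|J_1|\asymp|J|^d$. If the constant $\eta_1$ is small, then by Koebe's theorem and compactness
\begin{equation}\label{thin}
F^r(y)\in D(J_r,\eta/3),\qquad|DF^{r-1}(Fy)|\le C|J_r|/|J_1|
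\end{equation}
for $y\in D_J$ and $1\le r\le2p_k+1$. We also require $D_J\subset V_J$ whenever $V_J$ is defined.

Suppose $y\in D_J$ and $F^r(y)\in D_{J'}$ with $r\le2p_k$. By \eqref{thin} and Lemma~\ref{geom}(1), $J_{r+1}$ equals or touches $J'_1$. Hence \emph{an orbit segment of length $2p_k$ visits $\bigcup D_J$ at most $4N+1$ times}.

\subsection{Horizontal vectors}

A \emph{qc field} is a continuous vector field $\alpha$ with $\db\alpha\in L^\infty$. The Cauchy transform $\alpha(x)=\frac1\pi\int\frac{\mu(z)}{x-z}$ of a bounded, compactly supported $\mu$ is a qc field with $\db\alpha=\mu$. If $\alpha(0)=0$, it satisfies the standard estimate
\begin{equation}\label{zyg}
|\alpha(z)-z\,\alpha(x)/x|\le C(M)\,\|\mu\|_\infty|x|\qquad\text{for }|z|\le M|x|.
\end{equation}

A function $v$ is \emph{horizontal} if $v=\Delta_F\alpha$ on $P$ for some qc field $\alpha$ that vanishes at the critical points. Let $E^s_F\subset\BB_F$ be the space of horizontal vectors. By \eqref{DR}, $D\RR^k$ preserves horizontality.

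We will use the infinitesimal \emph{pull-back} of \cite{ALM}. Let $u$ be symmetric, continuous on $\overline U$ and holomorphic near the critical points, with $\db u$ bounded. Let $\alpha$ be a qc field that vanishes at the critical points and satisfies $u=\Delta_F\alpha$ on $P\cup\partial U$. Put
\[
\alpha'=(\alpha\circ F-u)/F'\ \text{ on }U,\qquad\alpha'=\alpha\ \text{ elsewhere}.
\]
This field is continuous across $\partial U$. It tends to $0$ at the critical points, where the numerator is $O(|z|^d\log(1/|z|))$. So $\alpha'$ is a qc field, it agrees with $\alpha$ on $P$, and
\begin{equation}\label{pull}
\db\alpha'=F^*\db\alpha-\db u/F'\quad\text{on }U.
\end{equation}
The construction can therefore be repeated.

Since $P$ is real and contains no periodic point, $F$ has no attracting or parabolic cycle and no Siegel disc. So $K$ has empty interior. The next proof is McMullen's argument \cite[Chapter 10]{M2}.

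\begin{Lemma}\label{nilf}
An $F$-invariant Beltrami differential $\mu$ vanishes almost everywhere on $K$.
\end{Lemma}

\begin{proof}
The orbit of almost every $x\in K$ converges to $P$ \cite[Theorem 3.9]{M2}. Suppose that such an $x$ is a Lebesgue point of $\mu$, is not precritical, and has $\mu(x)\neq0$. For a deep separated level $k$, let $n_k$ be the first time at which the orbit of $x$ enters some $V_J$ with $J$ critical. Then $n_k\to\infty$.

Pull $W_J$ back along the orbit. The pull-backs meet $P$ only while they follow the cycle, and they cannot follow it back to a critical interval, because the entry is the first one. So the inverse branch is univalent. It has bounded distortion on $V_J$, and its image of $V_J$ shrinks to $x$ because $K$ has empty interior.

Along a subsequence, the rescalings of $\mu|_{V_J}$ therefore converge in measure to $\mu(x)\overline{\psi'}/\psi'$ with $\psi$ univalent. This limit is invariant under a limit $G$ of $F_k^N$. Thus the holomorphic function $((\psi\circ G)'/\psi')^2$ is nonnegative, and hence constant. This is impossible, since it vanishes at $0$ but not identically.
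\end{proof}

Let $\mathcal V$ be the space of symmetric holomorphic vector fields $\gamma$ on $\C_N\setminus K$ that tend to $0$ at infinity and for which $\Delta_F\gamma$ extends holomorphically across $K$. The next lemma is Lyubich's horizontal--vertical decomposition \cite{L1,Sm2,LSW}. We prove the form that we need.

\begin{Lemma}\label{hor}
\leavevmode
\begin{enumerate}
\item For $v\in E^s_F$ there is a symmetric qc field $\alpha$ with $v=\Delta_F\alpha$ on $F^{-1}(U)$, $\db\alpha=0$ on $K$, and $|\alpha|+|\db\alpha|\le C\|v\|$. It is real if $v$ is real.
\item $E^s_F$ is closed and has codimension $N$. For $\gamma\in\mathcal V$ we have $|\gamma|\le C\|[\Pi\Delta_F\gamma]\|$ outside $U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $U'=F^{-1}(U)$. Given $v\in\BB_F$, multiply $-v/F'$ by a real symmetric cut-off function that equals $1$ near $\partial U'$ and has compact support in $U\setminus K$. The resulting field solves $v=\Delta_F\hat\alpha$ on $\partial U'$. Keep it outside $U'$, and use the equation to define $\hat\alpha$ on $U'\setminus K$. Then $|\db\hat\alpha|\le C\|v\|$. Let $\alpha$ be the Cauchy transform of $\db\hat\alpha$, extended by $0$ on $K$. Then $\gamma_v=\hat\alpha-\alpha$ belongs to $\mathcal V$, we have $v=\Delta_F\alpha+\Delta_F\gamma_v$ on $U'$, and $|\gamma_v|\le C\|v\|$ outside $U$.

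Now let $u$ be holomorphic and horizontal, and let $\beta$ be a field on $\C_N\setminus K$ with $\db\beta$ bounded and $u=\Delta_F\beta$ on $\overline{U'}\setminus K$. Modify $\beta$ inside $U'$ so that near $K$ it is a qc field solving the equation on $P$. Then iterate the pull-back for $F:U'\to U$. By \eqref{pull} the iterates are equicontinuous, and off $K$ they stabilize to $\beta$. So $\beta$ extends to a qc field solving the equation on $U'$. By Lemma~\ref{nilf}, $\db\beta=0$ on $K$.

Taking $\beta=\hat\alpha$ shows that $\hat\alpha=\alpha$ when $v$ is horizontal, which proves (1). Taking $\beta=\gamma\in\mathcal V$ shows that $\Delta_F\gamma$ is horizontal only if $\gamma=0$. Hence $v\mapsto\gamma_v$ has kernel $E^s_F$ and sends $\Pi\Delta_F\gamma$ to $\gamma$. It remains to show that $\dim\mathcal V=N$.

Split $L^2(\partial U)$ into the interior Hardy space $H_+$ and the space $H_-$ of exterior functions vanishing at infinity. Let $\pi$ be the projection onto $H_-$. Then $\mathcal V$ is the kernel of the operator $\gamma\mapsto\pi\Delta_F\gamma$, from symmetric fields in $H_-$ to symmetric functions in $H_-$. The term $\gamma\mapsto\pi(\gamma\circ F)$ is compact. The term $\gamma\mapsto\pi(F'\gamma)$ has the right inverse $u\mapsto\pi(u/F')$, and its kernel is spanned by $z^{1-d}$ on each fiber. So the operator is Fredholm of index $N$.

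To see that it is onto, let $q\,dz$ be symmetric, with $q\in H_+$ and $\oint_{\partial U}\Delta_F\gamma\cdot q\,dz=0$ for all $\gamma$. Put $Q=F'q\,dz^2$. Then $F_*Q$ is holomorphic on $V$, and the condition says that its rotational average on $U$ equals $Q$. Hence
\[
\int_U|Q|\le\int_U|F_*Q|\le\int_V|F_*Q|\le\int_U|Q| .
\]
So $F_*Q$ vanishes on $V\setminus U$, and $Q=0$.
\end{proof}

\section{Poincar\'e series and the Key Lemma}

We identify a quadratic differential $Q\,dz^2$ with the function $Q$. Thus $F_*Q(z)=\sum_{F(y)=z}Q(y)/F'(y)^2$, which we restrict to $U$. Let $\mathcal Q$ be the space of integrable holomorphic differentials on $U\setminus P$. For $S\in\mathcal Q$ and $0<t<1$, the series $Q=\sum t^nF_*^nS$ converges in $\mathcal Q$, and $Q=S+tF_*Q$.

In this section $k$ is a separated level, with $k=0$ or $k\ge m$. Fix a small constant $\rho>0$. For critical $J$, let $B_J$ be the disc with center $\rho|J|e^{i\pi/(2d)}$ and radius $\rho|J|/(4d)$. It lies well inside the sector $0<\arg z<\pi/d$, and both sides of this sector are mapped into $\R$.

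\subsection{A Harnack inequality}

\begin{Lemma}\label{harnack}
Let $\Omega\subset U\setminus P$ be a simply connected domain. Let $X\subset\Omega$ be a continuum containing $B_J$, with $\diam X\le M|J|$ and $\dist(X,\partial\Omega)\ge|J|/M$. Then
\[
\sup_X|Q|\le C(M)\Big(\sup_{B_J}|Q|+|J|^{-2}\|S\|_1\Big).
\]
\end{Lemma}

\begin{proof}
Write $B=B_J$, and let $B'$ be the concentric disc of half the radius. Every inverse branch $\varphi$ of an iterate of $F$ is univalent on $\Omega$, takes values in $U\setminus P$, and has bounded distortion on $X$. These branches form a tree, in which the ancestors of $\varphi$ are the branches $F^i\circ\varphi$. Let $|\varphi|$ denote the depth of $\varphi$.

Call $\varphi\ne\mathrm{id}$ \emph{stopped} if $\varphi(X)\subset B$. Let $\mathcal T$ be the set of branches with no stopped proper ancestor, and let $\mathcal T'\subset\mathcal T$ consist of the stopped ones. Regrouping the absolutely convergent series gives
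\begin{equation}\label{renew}
Q=\sum_{\varphi\in\mathcal T\setminus\mathcal T'}t^{|\varphi|}\varphi^*S+\sum_{\varphi\in\mathcal T'}t^{|\varphi|}\varphi^*Q\qquad\text{on }\Omega .
\end{equation}

We claim that the sets $\varphi(B')$, $\varphi\in\mathcal T$, overlap with bounded multiplicity. The map $F:U\setminus F^{-1}(\R)\to V\setminus\R$ is a covering, so it expands the hyperbolic metric of $V\setminus\R$. On $B'$ it expands by a definite factor, because the ray $\arg z=\pi/d$ lies in $F^{-1}(\R)$ and passes at a bounded hyperbolic distance.

Suppose $x\in\varphi_1(B')\cap\dots\cap\varphi_L(B')$, where the branches have depths $n_1<\dots<n_L$ and $L\ge3$. The orbit of $x$ visits $B'$ at these times, and it is non-real up to time $n_L$. Consider the proper ancestor $\psi=F^{n_2}\circ\varphi_L$ of $\varphi_L$. It maps $F^{n_L}x\in B'$ to $F^{n_2}x\in B'$, and its derivative there is exponentially small in $L$. For large $L$ this forces $\psi(X)\subset B$, contrary to $\varphi_L\in\mathcal T$. The claim follows.

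For $z\in X$ we have $|\varphi'(z)|^2\le C|J|^{-2}\operatorname{area}\varphi(B')$. For $\varphi\in\mathcal T'$ the sets $\varphi(B')$ lie in $B$. So the second sum in \eqref{renew} is at most $C\sup_B|Q|$.

By Koebe's theorem, $\varphi(X)$ has quasihyperbolic diameter at most some $R=R(M)$ in $U\setminus P$. Let $S^\#(x)$ be the supremum of $|S|$ on the quasihyperbolic ball of radius $R$ about $x$. The mean value inequality and Fubini's theorem give $\|S^\#\|_1\le C(R)\|S\|_1$. Since
\[
|\varphi^*S(z)|\le C|J|^{-2}\int_{\varphi(B')}S^\#,
\]
the claim bounds the first sum by $C|J|^{-2}\|S\|_1$.
\end{proof}

We apply the lemma with $\Omega$ equal to $W_J$ slit along $J$ and along one of the two adjacent real rays. It then bounds $Q$ on every compact part of $W_J\setminus J$, uniformly after rescaling.

\subsection{Loss of mass}

The cancellation in $Q=S+tF_*Q$ is measured by the density
\[
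\Lambda(z)=|S(z)|+t\sum_{F(y)=z}\frac{|Q(y)|}{|F'(y)|^2}-|Q(z)|\ge0 .
\]
Integrating gives $\int_U\Lambda\le\|S\|_1$.

Let $z,F(z),\dots,F^n(z)\in U$, and put $q_r=t^{-r}(F^r)^*Q(z)$. In the expression for $Q(F^{r+1}z)$, separate the term coming from the preimage $F^rz$ from all the other terms. The triangle inequality gives
\[
|q_r|+|q_{r+1}-q_r|-|q_{r+1}|\le t^{-r-1}\Lambda(F^{r+1}z)\,|DF^{r+1}(z)|^2 .
\]
Summing over $r$, we obtain
\begin{equation}\label{loss}
|q_0|+|q_n-q_0|-|q_n|\le t^{-n}\sum_{r=1}^n\Lambda(F^rz)\,|DF^r(z)|^2 .
\end{equation}

Define the loss and the source at level $k$ by
\[
\mathcal L_k=\sum_{J\text{ critical}}\ \sum_{r=1}^{\ell(J)}\int_{F^r(B_J)}\Lambda,\qquad
\mathcal S_k=\sum_{J\text{ of level }k}\int_{V_J}|S| .
\]
Then
\begin{equation}\label{sum}
\mathcal S_k\le C\|S\|_1,\qquad\sum_k\mathcal L_k\le C\|S\|_1 .
\end{equation}
The first bound is the bounded overlap of the sets $V_J$.

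For the second, Koebe's theorem shows that a point $z\in F^r(B_J)$ satisfies $|\operatorname{Im}z|\asymp|J_r|$ and $\dist(z,J_r)\le C|J_r|$. Given $z$, each such interval $J_r$ contains in its interior one of boundedly many points of a grid of mesh $c|\operatorname{Im}z|$. The intervals of all levels around one grid point are nested, and their lengths decrease geometrically. So only boundedly many of them have length comparable to $|\operatorname{Im}z|$. Hence the sets $F^r(B_J)$ of all levels together overlap with bounded multiplicity.

\begin{Lemma}\label{vanish}
For all $M,\delta,\tau>0$ there is $\sigma>0$ with the following property. Suppose that $t^{p_k}\ge1/2$, $\|S\|_1\le1$ and $\mathcal L_k+\mathcal S_k\le\sigma$, and that $|J|^2|Q|\le M$ on $B_J$ for all critical $J$ of level $k$. Then $|J|^2|Q|\le\tau$ on $V_J\setminus D(J,\delta)$ for all these $J$.
\end{Lemma}

\begin{proof}
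Take a sequence of such data, with $F$, $k$, $t$ and $S$ all varying and $\sigma\to0$. Use the charts $z=\lambda_Jx$, which preserve the $L^1$ norm of a differential. Pass to a subsequence along which $F_k\to G$, the ranges $V_J\Subset W_J$ converge to ranges $V_\infty\Subset W_\infty$ for $G$, and the $N$ numbers $t^{\ell(J)}$ converge to numbers $s_j\in[1/2,1]$. By Lemma~\ref{harnack} we may also assume that $Q\to q$ locally uniformly on $W_\infty\setminus\I$. We must show that $q=0$.

Integrate \eqref{loss} over $B_J$, with $n=\ell(J)$. Since $\mathcal L_k\to0$, the limit of the left side vanishes. So on the rescaled disc in the $j$-th fiber, $q(x)$ lies on the segment from $0$ to $s_j^{-1}G^*q(x)$. A real-valued meromorphic function is constant, so
\begin{equation}\label{prop}
s_j\,q=\kappa_j\,G^*q,\qquad0\le\kappa_j\le1 .
\end{equation}
By analytic continuation, \eqref{prop} holds on the $j$-th fiber of $G^{-1}(W_\infty\setminus\I)$, which is connected.

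Next, return to $F$ and expand $Q=S+tF_*Q$ backwards along the cycle, from $V_{J_\ell}$ to $V_J$. On $V_{J_\ell}$ this gives
\begin{equation}\label{split}
Q=t^\ell(F_k)_*Q+S_k+h .
\end{equation}
Here $S_k$ collects the pull-backs of $S$ from the sets $V_{J_r}$, $1\le r\le\ell$, so $\|S_k\|_1\le\mathcal S_k$. The term $h$ collects the pull-backs of $Q$ from the $d-1$ nontrivial rotations of each $V_{J_r}$, $1\le r<\ell$. These rotated domains miss $P$. Indeed, a point of $P$ whose image lies in $V_{J_{r+1}}$ is mapped into $J_{r+1}$, and so belongs to $J_r$. Therefore $h$ is holomorphic on all of $V_{J_\ell}$.

By \eqref{split}, $h$ converges in $L^1_{\rm loc}(V_\infty\setminus\I)$. By the maximum principle it converges locally uniformly on $V_\infty$ to a holomorphic differential $h_\infty$. From \eqref{prop} and $G_*G^*q=d\,q$ we get
\[
h_\infty=(1-d\kappa_j)\,q\qquad\text{on the $(j+1)$-st fiber.}
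\]

Suppose that $h_\infty\not\equiv0$ on some fiber. Then on that fiber $q$ is holomorphic and nonzero, and by \eqref{prop} it is a constant multiple of $(G^N)^*q$. Hence
\[
\operatorname{ord}_xq+2=\deg_x(G^N)\,\big(\operatorname{ord}_{G^Nx}q+2\big).
\]
So the critical point $0$ and all its iterated preimages are zeros of $q$. They lie in the compact set $K(G)$, so they are finite in number, and $0$ is periodic. The formula for the orders, applied around this cycle, gives a contradiction.

Thus $h_\infty\equiv0$. Choose a polynomial-like range $V'\Subset V_\infty$ for $G$. Integrating \eqref{split} over $V'$, and using that $Q$ is integrable, we get
\[
\int_{V'\setminus F_k^{-1}(V')}|Q|\le\|S_k\|_1+\int_{V'}|h|\longrightarrow0 .
\]
So $q$ vanishes on an open subset of every fiber, and $q=0$.
\end{proof}

\subsection{Proof of the Key Lemma}

Put $M(Q)=\max_J|J|^2\sup_{B_J}|Q|$, the maximum being over the critical intervals of level $k$. Suppose $M(Q)\ne0$, and normalize it to be $1$. If $\|S\|_1$ were below a suitable constant, then \eqref{sum} and Lemma~\ref{vanish} would give $M(Q)\le1/2$. Hence $M(Q)\le C\|S\|_1$. Lemma~\ref{harnack} now gives the Key Lemma. \qed

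\medskip
For $x\notin U$, let $S^x(z)=1/(x-z)$ on the fiber of $x$ and $S^x=0$ on the other fibers. Let $Q^x$ be the corresponding series.

\begin{Lemma}\label{decay}
For every $\tau>0$ there is $n_\tau$ with the following property. For each $t<1$ close enough to $1$, there is a separated level $k\in[m,n_\tau]$ such that $|J|^2|Q^x|\le\tau$ on $V_J\setminus D(J,\eta_1/2)$, for all $x\notin U$ and all critical $J$ of level $k$.
\end{Lemma}

\begin{proof}
The family $\{S^x\}$ is totally bounded in $L^1(U)$, uniformly in $F$. By the Key Lemma it suffices to treat a finite set of points $x$, whose cardinality is bounded in terms of $\tau$ and $\eps$. The functions $S^x$ are uniformly bounded near $\I$, so $\mathcal S_k\le C\sum_J|J|^2\to0$ uniformly as $k\to\infty$.

By \eqref{sum}, for each $x$ at most $C/\sigma$ levels have $\mathcal L_k>\sigma$. One of any two consecutive deep levels is separated. So within a bounded range there is a separated level at which $\mathcal L_k$ and $\mathcal S_k$ are small for all the chosen $x$. Lemma~\ref{vanish} applies at this level, its bound on $B_J$ being supplied by the Key Lemma.
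\end{proof}

\section{Expansion transverse to the hybrid classes}

We show that every perturbation $w$ of $F_k$ is produced, up to a horizontal vector, by a perturbation of $F$ of controlled size.

\subsection{Solving the cohomological equation}

For each critical $J$ of level $k$, define on $D_J$
\[
e(z)=\lambda_{J_\ell}\,w(z/\lambda_J)\big/DF^{\ell-1}(F(z)).
\]
Then $|e|\le C|J_1|\sup|w|\le C|J|^d\sup|w|$. Let $\chi$ be a symmetric cut-off function supported in $\bigcup D_J$. We require it to equal $1$ near the part of $P$ in the critical intervals, and $0$ near the rest of $P$. We also require $\chi e$ to be Lipschitz. Put $\nu=e\,\db\chi/F'$.

\begin{Lemma}\label{dual}
Suppose that, for a sequence of values $t\to1$,
\[
\Big|\int\nu Q\Big|\le A\|S\|_1\ \text{ for all }S\in\mathcal Q,\qquad
\Big|\int\nu Q^x\Big|\le A'\ \text{ for all }x\notin U .
\]
Then there are a symmetric function $v$, holomorphic on $U$ and continuous on $\overline U$, and a Cauchy transform $\alpha$ vanishing at the critical points, such that $|v|\le CA'$, $|\db\alpha|\le A$, and
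\begin{equation}\label{coh}
v-\chi e=\Delta_F\alpha\quad\text{on }P\cup\partial U .
\end{equation}
Moreover, $D\RR^k(\Pi v)-w$ is horizontal. The second hypothesis always holds with $A'=CA$.
\end{Lemma}

\begin{proof}
Let $\mu_t=\sum_{n\ge0}t^n(F^*)^n\nu$, with pull-backs extended by zero outside $U$. This differential is bounded and symmetric. It satisfies $\mu_t-tF^*\mu_t=\nu$ and $\int\mu_tS=\int\nu Q$. Let $\alpha_t$ be its Cauchy transform. Then
\[
v_t=t\,\alpha_t\circ F-F'\alpha_t+\chi e
\]
is symmetric, and $\db v_t=0$ on $U$. Outside $U$ we have $|\alpha_t|\le A'$. So $|v_t|\le CA'$ by the maximum principle.

By the Hahn--Banach theorem there is $\tilde\mu_t$ on $U$ with $|\tilde\mu_t|\le A$ that defines the same functional on $\mathcal Q$ as $\mu_t$. The kernel $1/(x-z)$ belongs to $\mathcal Q$ when $x\in P$ or $x\notin U$. So the Cauchy transform $\tilde\alpha_t$ of $\tilde\mu_t$ agrees with $\alpha_t$ at all these points. The fields $\tilde\alpha_t$ are equicontinuous. Along a subsequence $\tilde\alpha_t\to\alpha$, and then $v_t\to v$ uniformly on $\overline U$. This gives \eqref{coh}.

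Inserting \eqref{coh} into \eqref{DR} gives, for $z\in P\cap J$,
\[
\partial_vF^\ell(z)=\alpha(F^\ell z)-DF^\ell(z)\alpha(z)+\lambda_{J_\ell}w(z/\lambda_J).
\]
So $D\RR^k(\Pi v)-w$ is horizontal. The last assertion holds because $\|S^x\|_1\le C$.
\end{proof}

At a separated level $k\ge m$, we take $\chi=1$ on $D(J,\eta_1/2)$ and its rotations, with $|\nabla\chi|\le C/|J|$. Then $|\nu|\le C\|w\|$, and $\nu$ is supported in the sets $V_J\setminus D(J,\eta_1/2)$. By the Key Lemma, Lemma~\ref{dual} applies with $A=C\|w\|$.

\subsection{Touching intervals}

A level that is not separated needs one additional step.

\begin{Lemma}\label{touch}
Suppose that $F$ and $G=\RR F$ belong to $\CC(\eps_0)$, and that the intervals of level $1$ touch. For every $w\in\BB_G$ there is $v\in\BB_F$ with $\|v\|\le C\|w\|$ such that $D\RR v-w$ is horizontal.
\end{Lemma}

\begin{proof}
Let $\|w\|=1$. Only the values of $w$ on the rescaled sets $D_J$ will be used. The periodic endpoints of level $1$ form one orbit of period $N$. The square of its multiplier is the multiplier of $-1$ for $G$, so this orbit is uniformly repelling. Let $b$ be its point in the zeroth fiber. By Lemma~\ref{geom}, $c\le|b|\le1-c$.

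We first reduce to the case $w'(-1)=0$. Let $v_0=(z^d-1)(z^d-b^d)$ on the zeroth fiber and $v_0=0$ on the others. This perturbation does not move the orbit of $b$, and it changes the logarithm of its multiplier at a rate bounded away from $0$. In the direction $w$, the logarithm of the multiplier of $-1$ for $G=(g_j)$ changes at the rate $\sum_jw_j'(-1)/g_j'(-1)$. So after subtracting a bounded multiple of $D\RR v_0$ from $w$, we may assume that this sum is zero. We can then subtract $\Delta_G$ of a field $c_jz(z^d-1)$, with bounded $c_j$, to make $w'(-1)=0$ on every fiber.

Now $e$ vanishes to second order on the set $T$ of points $\omega\lambda_J$, where $\omega^d=1$ and $J$ is critical of level $1$. Let $\chi$ be supported in the rotated copies of the rhombi
\[
\{\operatorname{Re}z\in J,\ |\operatorname{Im}z|\le\eta_1\dist(\operatorname{Re}z,\partial J)\}.
\]
Let it equal $1$ on the copies of the rhombi of half that height, with $|\nabla\chi|\le C/\dist(z,T)$. Then $|\nu(z)|\le C\dist(z,T)$.

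The part of the support of $\nu$ at distance about $2^{-i}$ from $T$ is a union of boundedly many pieces $Z$. Linearizing at the orbit of $b$, we find for each piece an integer $n\le C(i+1)$ with the following property: $F^n$ maps $Z$ injectively into the ranges of level $0$, at a definite distance from $\R$. By \eqref{loss} and the Key Lemma at level $0$,
\[
\int_Z|Q|\le t^{-n}\Big(\int_{F^n(Z)}|Q|+n\|S\|_1\Big)\le Ct^{-n}(n+1)\|S\|_1 .
\]
For $t$ close to $1$, it follows that
\[
\int|\nu Q|\le C\sum_{i\ge0}2^{-i}t^{-C(i+1)}(i+1)\|S\|_1\le C\|S\|_1 .
\]
Now apply Lemma~\ref{dual}.
\end{proof}

\subsection{Lifting perturbations}

\begin{prop}\label{lift}
Let $n>m$ and $w\in\BB_{F_n}$. There is $v\in\BB_F$ such that
\[
D\RR^nv-w\in E^s_{F_n},\qquad\|v\|\le C\|w\|,\qquad\|D\RR^nv\|\le C\|w\| .
\]
\end{prop}

\begin{proof}
Let $\|w\|=1$. If level $n$ is separated, put $k=n$. Otherwise put $k=n-1$. In that case level $k$ is separated and $p_n=2p_k$, and we replace $w$ by the vector in $\BB_{F_k}$ given by Lemma~\ref{touch}. In both cases, Lemma~\ref{dual} at level $k$ gives $v$ and $\alpha$ with $|v|+|\db\alpha|\le C$. The vector $\Pi v$ has the first two properties. It remains to bound $D\RR^nv$.

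Let $\alpha_0=\alpha,\alpha_1,\alpha_2,\dots$ be the successive pull-backs of $\alpha$, with $u=v-\chi e$. By \eqref{pull}, $\db\alpha_i$ is a pull-back of $\db\alpha$ plus one pull-back of $\nu$ for each visit of the orbit to $\bigcup D_J$. By the bound on the number of visits, $|\db\alpha_i|\le C$ for $i\le2p_k$. All the $\alpha_i$ are Cauchy transforms, and they agree on $P$.

Let $J$ be a critical interval of level $n$. The point $x=F^{p_n}(0)\in P\cap J$ satisfies $|x|\ge c|J|$, since otherwise $F_n^N$ would have an attracting fixed point. By \eqref{zyg}, on $\lambda_JV_{F_n}$ all the $\alpha_i$ with $i\le2p_k$ are within $C|J|$ of one and the same linear field. For $z\in\lambda_JU_{F_n}$ and $\ell=\ell(J)$, the pull-back relations telescope to
\[
\partial_vF^\ell(z)=\alpha_0(F^\ell z)-DF^\ell(z)\alpha_\ell(z)+\sum_{r=0}^{\ell-1}DF^{\ell-r-1}(F^{r+1}z)\,(\chi e)(F^rz).
\]
The linear parts of the first two terms are removed by $\Pi$ in \eqref{DR}. What remains of them is $O(|J_\ell|)$.

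The sum has at most $4N+1$ nonzero terms. For such a term, $F^rz\in D_{J'}$ for some critical $J'$ of level $k$. Put $J^*=J'_{\ell-r}$. By \eqref{thin}, the term is $O(|J^*|)$, and $F^\ell z\in D(J^*,\eta/3)$. The point $F^\ell z$ is also within $C|J_\ell|$ of $J_\ell$, and the interval of level $k$ containing $J_\ell$ has length comparable to $|J_\ell|$. If $|J^*|$ were much larger than $|J_\ell|$, that interval would lie in $D(J^*,\eta)$, contrary to Lemma~\ref{geom}(1). So every term is $O(|J_\ell|)$, and $\|D\RR^nv\|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
Increase $m$ by one. By Proposition~\ref{lift}, for $n\ge m$ the map induced by $D\RR^n$ on the quotients by horizontal vectors is onto. Both quotients have dimension $N$, so this map is bijective, and
\begin{equation}\label{noncontr}
\|[v]\|\le C\|[D\RR^nv]\| .
\end{equation}

Now let $\eps=\eps_0$ and $\tau>0$. Some level $k\in[m,n_\tau]$ satisfies the conclusion of Lemma~\ref{decay} for a sequence of values $t\to1$. At this level, Lemma~\ref{dual} applies with $A'=C\tau\|w\|$. Therefore $\|[v]\|\le C\tau\|[D\RR^kv]\|$. Since $k\ge n(\eps_0)$, we may apply \eqref{noncontr} to $F_k$. For small $\tau$ and $n_*=n_\tau+m$ we obtain
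\[
\|[v]\|\le\tfrac12\|[D\RR^{n_*}v]\| .
\]
For general $\eps$ and $n$, iterate this inequality, and use \eqref{noncontr} for an initial and a final block of bounded length.
\end{proof}

\section{Contraction along hybrid classes and the hyperbolic splitting}

\subsection{Contraction}

We adapt Sullivan's Teichm\"uller argument \cite{Su} to vector fields. It uses the Reich--Strebel inequality \cite{RS}, which is the following statement. Suppose that a quasiconformal map of a disc has Beltrami coefficient $\nu$, and has the same boundary values as an $M_0$-quasiconformal map. Then every holomorphic quadratic differential $q$ with $\|q\|_1=1$ satisfies
\begin{equation}\label{RS}
\frac1{M_0}\le\int|q|\,\frac{\big|1-\nu q/|q|\big|^2}{1-|\nu|^2}.
\end{equation}

Put $V^L=F^{-L}(U_F)$, and let $v$ be a real horizontal vector. A \emph{solution of depth $L$ and size $(a,b)$} for $v$ is a real symmetric qc field $\alpha$ on $V^L$ such that
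\begin{itemize}
\item $v=\Delta_F\alpha$ on $V^{L+1}$;
\item $|\db\alpha|\le a$, and $\db\alpha=0$ on $K$;
\item $\alpha$ is within $b$ of a linear field.
\end{itemize}

\begin{Lemma}\label{round}
There are $L_0$ and $\kappa_1<1$, depending only on $\eps_0$, $N$ and $d$, with the following property. For all $\eps$ and $L$ there are $n_1$ and $C$ such that, if $v$ has a solution of depth $L$ and size $(a,b)$ and $n\ge n_1$, then $\|D\RR^nv\|\le C(a+b)$, and $D\RR^nv$ has a solution of depth $L_0$ and size $(\kappa_1a,\,Ca+b/2)$.
\end{Lemma}

\begin{proof}
We may assume $a>0$. Put $G=F_n$. For large $n$ the cycle of domains of $G$ lies in $V^{L+1}$. So the fields $\alpha(\lambda_Jx)/\lambda_J$, corrected by a linear field, solve the equation for $D\RR^nv$ on $U_G$. We keep the name $\alpha$ for them.

On $V^L$, the original field is the sum of a linear field, the Cauchy transform of $\db\alpha$, and a holomorphic field of size $O(a+b)$. By \eqref{zyg} and Taylor's formula, for large $n$ the rescaled field is within $Ca+b/2$ of a linear field on $V_G$. This bounds $\|D\RR^nv\|$. It remains to reduce $\db\alpha$ while changing $\alpha$ by at most $Ca$.

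\emph{Step 1: the coefficient is not extremal.} Let $\mu=\db\alpha/a$, extended by zero outside $V^L$. For $0<s<1$, let $H$ be the quasiconformal map with coefficient $s\mu$ that fixes $0$, $1$ and $\infty$ in each fiber. Then $H\circ F\circ H^{-1}$ is an infinitely renormalizable extended map, and its modulus is bounded below in terms of $\eps$, $L$ and $s$. By Theorem~\ref{bounds}, for large $n$ its $n$-th renormalization $\tilde G$ lies in $\CC(\eps_0)$, as does $G$. After rescaling, $H$ conjugates $G$ to $\tilde G$ near $K(G)$.

Work in one fiber, and let $\Omega=\widehat\C\setminus K(G)$. By straightening \cite{DH1} and B\"ottcher's theorem, there is a quasiconformal map from $\Omega$ to the exterior of the unit disc that conjugates $G^N$ to $z\mapsto z^{d^N}$ near the boundary. Its dilatation is bounded in terms of $\eps_0$. The same holds for $\tilde G$. An orientation-preserving circle homeomorphism commuting with $z\mapsto z^{d^N}$ is a rotation. Hence $H|_\Omega$ has the same ideal boundary values as an $M_0$-quasiconformal map, where $M_0>1$ is independent of $s$, $\eps$ and $L$.

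Fix $s$ by $s^2=(M_0-1)/(M_0+1)$. For $\|q\|_1=1$, inequality \eqref{RS} gives
\[
\frac{1-s^2}{M_0}\le1+s^2-2s\operatorname{Re}\int_\Omega\mu q .
\]
So $|\int_\Omega\mu q|\le\kappa:=2s/(1+s^2)<1$.

\emph{Step 2: a better coefficient.} By the Hahn--Banach theorem there is $\tilde\mu$ on $\Omega$, with $|\tilde\mu|\le\kappa$, that has the same pairings as $\mu$ with integrable holomorphic differentials. By averaging, we may take it real and symmetric. Let $\xi$ be the qc field on the sphere that vanishes at three points of $K(G)$, with $\db\xi=a(\tilde\mu-\mu)$ on $\Omega$ and $\db\xi=0$ on $K(G)$.

Testing against differentials with four simple poles in $K(G)$ shows that $\xi=0$ on $K(G)$. In particular $\xi$ is real and symmetric. Since $K(G)$ is connected in each fiber, we can also put one pole at $z$ and three in $K(G)$, with all mutual distances comparable to $\varrho(z):=\dist(z,K(G))$. This gives $|\xi|\le Ca\varrho$ on $V_G$. In the rest of the proof $C$ depends only on $\eps_0$, $N$ and $d$.

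\emph{Step 3: restoring invariance.} Whenever $G^j(z)\in\overline{U_G}\setminus K(G)$, we have
\begin{equation}\label{koebe}
|DG^j(z)|\,\varrho(z)\asymp\varrho(G^jz),
\end{equation}
uniformly in $j$. This is Koebe's theorem for the external map, whose inverse branches extend across the circle by reflection. So the pull-backs $\xi_j=(G^j)^*\xi$ satisfy $|\xi_j|\le Ca\varrho$. Since $\mu$ is invariant, they also satisfy $|\db(\alpha+\xi_j)|\le\kappa a$. Put
\[
\hat\xi=\frac1{L_0}\sum_{j=0}^{L_0-1}\xi_j,\qquad\zeta=G^*\hat\xi-\hat\xi=\frac{\xi_{L_0}-\xi_0}{L_0}.
\]
Then $|\zeta|\le Ca\varrho/L_0$ and $|\db\zeta|\le4a/L_0$.

Let $Y=\overline{U_G}\setminus G^{-1}(U_G)$. Choose a real symmetric cut-off function $\psi$ on $Y$, with bounded gradient, equal to $0$ on the outer boundary and to $1$ on the inner boundary. On $G^{-L_0}(Y)$ put
\[
\xi'=\hat\xi+(\psi\circ G^{L_0})\,\zeta .
\]
On the inner boundary $\xi'=G^*\xi'$. So $\xi'$ extends to an invariant field on $G^{-L_0}(U_G)\setminus K(G)$. By \eqref{koebe},
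\[
|\xi'|\le Ca\varrho,\qquad|\db(\alpha+\xi')|\le(\kappa+C/L_0)\,a .
\]
These bounds hold first on $G^{-L_0}(Y)$, and then everywhere by invariance.

Extend $\xi'$ by zero on $K(G)$. Multiplying by cut-off functions of $\varrho$ shows that the extension is a qc field with $\db\xi'=0$ on $K(G)$. Fix $L_0$ so that $\kappa_1=\kappa+C/L_0<1$. Then $\alpha+\xi'$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem B(1) and B(3)]
For (1), we may assume that $v$ is real. By Lemma~\ref{hor}, it has a solution of depth $0$ and size $(C\|v\|,C\|v\|)$. Apply Lemma~\ref{round} once with $(\eps,0)$, and then repeatedly with $(\eps_0,L_0)$. The successive sizes satisfy $a_{i+1}\le\kappa_1a_i$ and $b_{i+1}\le Ca_i+b_i/2$. So they decay exponentially, and (1) follows after increasing $m$.

For (3), choose a representative $w$ of $[D\RR^nv]$ with $\|w\|\le2\|[D\RR^nv]\|$. Let $v'$ be the lift of $w$ given by Proposition~\ref{lift}. By \eqref{noncontr}, $v-v'$ is horizontal. So by (1),
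\[
\|D\RR^nv\|\le\|D\RR^nv'\|+C\theta^n\|v-v'\|\le C\big(\|w\|+\theta^n\|v\|\big).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems A and C}

\begin{proof}[Proof of Theorem A]
Put $E^s_k=E^s_{F_k}$. Then part (1) is Theorem B(1). We construct $E^u_0$; the other spaces $E^u_k$ are constructed in the same way.

Let $y\in\BB_{F_0}/E^s_0$. For $n\ge m$, the class $y$ has a unique preimage under $D\RR^n$ in $\BB_{F_{-n}}/E^s_{-n}$. By Theorem B(2), this preimage has a representative $w_n$ with $\|w_n\|\le C\theta^n\|y\|$. Let $n'\ge n+m$. By Theorem B(3), the horizontal vector $D\RR^{n'-n}w_{n'}-w_n$ has norm at most $C\theta^n\|y\|$. By Theorem B(1),
\[
\|D\RR^{n'}w_{n'}-D\RR^nw_n\|\le C\theta^{2n}\|y\| .
\]
So $D\RR^nw_n$ converges to a vector $u(y)$ with $[u(y)]=y$. By Theorem B(3), $\|u(y)\|\le C\|y\|$.

By Theorem B(1), any bounded sequence of representatives gives the same limit. Hence $u$ is linear, and it commutes with $D\RR^n$. Let $E^u_0$ be its image. This is an $N$-dimensional complement of $E^s_0$, and the projection $v\mapsto u([v])$ has norm at most $C$. The spaces $E^u_k$ are invariant. For $v\in E^u_k$, Theorem B(2) gives
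\[
\|D\RR^nv\|\ge\|[D\RR^nv]\|\ge c\,\theta^{-n}\|[v]\|\ge c'\theta^{-n}\|v\| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem C]
All the maps $F=F_b$ belong to one class $\CC(\eps)$. Let $w$ be constant on each fiber. The series
\[
\gamma=-\sum_{i\ge0}(F^*)^i(w/F')
\]
converges locally uniformly off $K$, and it defines an element of $\mathcal V$ with $\Delta_F\gamma=w$. Evaluating this equation on $\partial U$ and using Lemma~\ref{hor}(2), we get $|w|\le C\|[\Pi w]\|$.

On each fiber, $\Pi w$ is a multiple of $z^d-1$, so it is tangent to the polynomial family. By dimension, every tangent vector $v=(u_j(z^d-1))_j$ has the form $\Pi w$. Hence $|u|\le C|w|\le C\|[v]\|$. Theorem B(2) completes the proof.
\end{proof}

\end{document}
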